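# Torsion of abelian varieties over compact Shimura curves

Claude

*Autonomous unpublished manuscript*

**Contents**

Introduction

1. Heights on Shimura curves
   - 1.1. Hecke correspondences
   - 1.2. Green's functions
   - 1.3. The height pairing
   - 1.4. Points in one Hecke orbit
2. Two relations in the Jacobian
   - 2.1. A functional equation
   - 2.2. Rational divisors
3. Consequences of the first relation
   - 3.1. Pairs of points
   - 3.2. A lower bound for the height
4. Galois representations
   - 4.1. The cyclotomic character
   - 4.2. Unstable vectors
5. Proof of the main theorems
   - 5.1. Proof of Theorem B
   - 5.2. Proof of Theorem A

References

## Introduction

We prove that in a family of abelian varieties over a compact Shimura curve, the number of rational torsion points grows at most polynomially with the degree of the ground field.

**Main result.** Let $(G,\mathcal D)$ be a Shimura datum embedded in the Siegel datum of a symplectic space $V$ over $\mathbb Q$. Assume that $\dim\mathcal D=1$ and that $G^{\rm ad}$ is anisotropic over $\mathbb Q$. A neat compact open subgroup $\mathcal K$ of $G(\mathbb A_f)$ preserving a lattice $V_{\mathbb Z}$ defines a projective curve $S$ and an abelian scheme $\mathcal A\to S$.

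**Theorem A.** *There are constants $C$ and $\kappa$, depending only on $\mathcal A\to S$, such that*
$$\#A(k)_{\rm tors}\le C\,[k:\mathbb Q]^{\kappa}$$
*for every number field $k$ and every abelian variety $A/k$ which is isomorphic over $\bar k$ to a fibre of $\mathcal A$.*

The theorem applies in particular to Mumford's families of abelian fourfolds [24]. These are attached to totally real cubic fields, and their general member has endomorphism ring $\mathbb Z$. We do not compute $\kappa$, and we do not treat the noncompact Shimura curves.

For elliptic curves, a bound depending only on the degree was obtained by Merel [22], after Mazur [21] and Kamienny [15]. The explicit bounds of Parent [27] are exponential in the degree. Yap [31] has recently given another proof of Merel's theorem.

One expects a polynomial bound for abelian varieties of any fixed dimension. Such bounds have been published for a fixed abelian variety (Masser; see [29]), for abelian varieties of CM type (Silverberg [30]), and for elliptic curves with everywhere good reduction (Hindry and Silverman [12]). The fibres of $\mathcal A$ have potentially good reduction everywhere [18], so reduction modulo small primes gives an exponential bound for their torsion [4]. I know of no better published bound for Mumford's families.

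**Shimura curves.** Let $F$ be a totally real field of degree $n$, and let $B$ be a division quaternion algebra over $F$ which is split at exactly one real place. Every group $G^{\rm ad}$ as above has the form $\mathrm{Res}_{F/\mathbb Q}(B^\times/F^\times)$. Fix an Eichler order $R_0$ of a suitable square-free level (see 1.1), and let $\mathfrak d$ be its discriminant. For an ideal $\mathfrak n$ prime to $\mathfrak d$, of norm $N$, let $R\subset R_0$ be an Eichler order of discriminant $\mathfrak d\mathfrak n$. Let $X$ be the canonical model over $F$ of
$$B^\times\backslash \mathcal H^\pm\times\widehat B^\times/\widehat F^\times\widehat R^\times .$$
It carries Hecke correspondences $\mathrm T(\mathfrak a)$ and an Atkin–Lehner involution $w$. Let $Y$ be the curve attached to $R_0$. For $x\in X(\bar F)$, let $h(x)\ge1$ be the height of the image of $x$ on $Y$ with respect to the canonical bundle.

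**Theorem B.** *For every $\varepsilon>0$ there are $c>0$ and $N_0$ with the following property. Let $N\ge N_0$, and let $x\in X(\bar F)$ be a non-CM point with $[F(x):F]\le N^c$. Assume that $\mathfrak n$ is square-free or that $h(x)\ge N^{10}$. Then some conjugate of $x$ over $F$ lies in $w\mathrm T(\mathfrak a)x$, for an ideal $\mathfrak a$ of norm at most $N^\varepsilon$.*

Bounding points through a quotient of rank zero is the method of [21], [15], [22]. Combining a rank bound with height estimates goes back to Dem'janenko [6] and Manin [19]. The closest earlier work is that of Parent [28]. He used the winding quotient and Arakelov theory to bound the heights of quadratic points on $X_0(p)$ which do not come from $X_0^+(p)$.

**Plan of proof.** We map $X$ to its Jacobian by the Hodge class, as in Zhang [33]. As in Gross–Zagier [11] and [33], we study the Néron–Tate pairings $\langle x,\mathrm T(\mathfrak a)y\rangle$ both as coefficients of a generating series and as sums of local intersection numbers.

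In Section 1 we show that $\langle x,x\rangle$ is close to $h(x)$, and that $\langle x,y\rangle$ is almost nonpositive when $x\ne y$. The latter is Mumford's inequality [23], with its dependence on $N$ controlled.

In Section 2 we obtain two relations from a functional equation. The first holds on the whole Jacobian. It has positive coefficients, has degree about $N$, and contains the identity about $N^{1/4}$ times. In Section 3 we use it to bound $\langle x,y\rangle$ from below. The second relation holds for divisors rational over $F$, by the rank zero theorem of [33]. For a Galois orbit of small degree it contradicts these bounds, unless the orbit is nearly stable under $w$. This gives Theorem B.

For Theorem A we must convert a torsion point into a point of $X$. Because the cyclotomic character has large image, a torsion point of large order is an unstable vector for the derived group of $G$. Kempf's parabolic subgroup then supplies a level $\mathfrak n$, together with a relation among the diagonal characters. The involution $w$ reverses this relation, so the conclusion of Theorem B cannot hold.

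**Notation.**

- $|\mathfrak a|$ is the norm of an ideal of $\mathcal O_F$, and $\widehat M=M\otimes\widehat{\mathbb Z}$.
- Implied constants depend on $F$, $B$, $R_0$ and the family $\mathcal A$, but not on $\mathfrak n$. A factor $N^{o(1)}$ is one which is $O_\delta(N^\delta)$ for every $\delta>0$.
- Heights are absolute. The sum $\sum_v$ runs over the places of a sufficiently large number field, with the usual normalizing weights.

## 1. Heights on Shimura curves

This section contains the estimates which come from intersection theory. We bound Green's functions in 1.2 and pass to the height pairing in 1.3. In 1.4 we treat two points joined by a Hecke correspondence of small degree.

### 1.1. Hecke correspondences

Let $\mathfrak n_0$ be the level of $R_0$. Consider the groups which uniformize $Y$ at the archimedean places and, by Čerednik's theorem [3], [1], at the ramified places of $B$. A nontrivial element of finite order in one of them generates a quadratic extension of $F$ from a finite list. We require $\mathfrak n_0$ to have, for each field in the list, a sufficiently large prime factor which is inert in it. These groups are then torsion-free. Such an $\mathfrak n_0$ can be chosen prime to any given ideal.

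The projection $\pi:X\to Y$ is now étale and is bijective on geometric components. Its degree $D$ satisfies $N\le D\le N^{1+o(1)}$. A component of $X$ has genus $g\asymp D$.

At a prime $\mathfrak p$ with $\mathfrak p^r\|\mathfrak n_0\mathfrak n$, we identify $R_{\mathfrak p}$ with the ring of integral matrices which are upper triangular modulo $\mathfrak p^r$. For any nonzero integral ideal $\mathfrak a$, not necessarily prime to the level, put
$$\mathrm T(\mathfrak a)[z,b]=\sum_\beta\,[z,b\beta].$$
Here $\beta$ runs through the elements of $\widehat R$ whose reduced norm generates $\mathfrak a$, modulo $\widehat R^\times$. The involution $w$ is right translation by the element with the following components:

- $\left(\begin{smallmatrix}0&1\\ \varpi^r&0\end{smallmatrix}\right)$ at $\mathfrak p^r\|\mathfrak n_0\mathfrak n$;
- a uniformizer at each ramified prime of $B$;
- $1$ elsewhere.

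These correspondences are étale, symmetric and defined over $F$, and $w$ commutes with every $\mathrm T(\mathfrak a)$.

A coset $\beta\widehat R^\times$ has additive volume $|\mathfrak a|^{-2}\mathrm{vol}(\widehat R^\times)$. A congruence $ad\equiv u\pmod{\mathfrak p^j}$ has at most $(j+1)|\mathfrak p|^j$ solutions $(a,d)$. Hence, uniformly in $\mathfrak n$,
$$\deg \mathrm T(\mathfrak a)\le|\mathfrak a|^{1+o(1)}.\tag{1.1.1}$$

**Lemma 1.1.1.** *Let $x$ be a non-CM point, and suppose that $y$ occurs in some $\mathrm T(\mathfrak a)x$. Then there is an ideal $\mathfrak a_0$ such that $y$ occurs in $\mathrm T(\mathfrak a)x$ exactly when $\mathfrak a=\mathfrak a_0\mathfrak k^2$ with $\mathfrak k$ integral, and it then has multiplicity one.*

*Proof.* Write $x=[z,b]$. The stabilizer of $z$ in $B^\times$ is $F^\times$, so $y=[z,b\beta]$ determines the coset $\beta\widehat F^\times\widehat R^\times$. The scalars $a$ with $a\beta\in\widehat R$ form a fractional ideal. ∎

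### 1.2. Green's functions

We use adelic line bundles and admissible pairings as in [32] and [34]. On each component of $Y$, let $\bar\omega$ be the dualizing sheaf of the stable model, with the Poincaré metric. We multiply the metric by a constant so that $\bar\omega$ is nef and its height $h$ is at least $1$.

On a component of $X$, put
$$\xi=\pi^*\bar\omega/(2g-2).$$
This is a nef class of degree one, with height $h_\xi=h/(2g-2)$, and $0\le\xi^2\ll1/D$. Let $\mu_v$ be its curvature measure at $v$. Let $g_v$ be the symmetric Green's function with
$$dd^c g_v(\cdot,y)=\mu_v-\delta_y,\qquad \int g_v(\cdot,y)\,\mu_v=0.$$
Put $e_v=-\inf g_v$. Let $e$ be the largest value of $\sum_v e_v$ among the components, and set
$$\mathcal E=De+\log^2(2N).$$

**Lemma 1.2.1.** *We have $\mathcal E\ll N^9$. If $\mathfrak n$ is square-free, then $\mathcal E\le N^{o(1)}$.*

*Proof. Archimedean places.* The component is a congruence quotient of $\mathcal H$, of volume $\asymp D$. Its first eigenvalue is at least $3/16$, by [13] and [9]. Its heat kernel $k_t$ is positive and is bounded by that of $Y$. Therefore $|k_t-1/\mathrm{vol}|\ll e^{-3t/16}$ for $t\ge1$. In the formula
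$$g_v=2\pi\int_0^\infty(k_t-1/\mathrm{vol})\,dt,$$
use positivity for $t\le 6\log 2D$ and the exponential bound for larger $t$. This gives $e_v\ll(\log 2D)/D$.

*Finite places.* Here $g_v$ is the sum of a nonnegative intersection number and the Green's function of the reduction graph. If $v\nmid\mathfrak d\mathfrak n$, then $X$ and $Y$ have good reduction and $\pi$ extends to a finite étale map [2]. So $e_v=0$.

In general $\mu_v$ is supported on the skeleton, because an open disc in $X$ maps into an open disc in $Y$. The Green's function of the graph, as a function of one variable, takes its minimum on the support of $\mu_v$. Its values at two points differ by at most the resistance between them. Hence $e_v$ is at most the largest resistance between two points of that support.

In particular, the finite part of $\sum e_v$ is at most the stable discriminant $\Delta$ of the component. Javanpeykar [14, Theorem 1.1.1] proves that $\Delta\le5\cdot10^8g^2\deg_B^5$, where $\deg_B$ is the Belyi degree. Since $\deg_B\ll D$, the first assertion follows.

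Now let $\mathfrak n$ be square-free. Suppose that $v\mid\mathfrak n_0\mathfrak n$. By [2], the graph has two vertices, which carry $\mu_v$, joined by one edge for each supersingular point. There are $\gg D$ edges. For $v\mid\mathfrak n$ this follows from the genus formula, and for $v\mid \mathfrak n_0$ it holds because $\pi$ is étale on the models. So the resistance between the vertices is $O(1/D)$ times the length of an edge. These places contribute $O((\log 2N)/D)$ in all.

If $B$ is ramified at $v$, Čerednik's theorem shows that the graph is regular with $\asymp D$ vertices, and $\mu_v$ is uniform on the vertices. The nontrivial eigenvalues of the graph are Hecke eigenvalues of Hilbert cusp forms. By [9], the spectral gap is bounded below independently of $\mathfrak n$. The heat kernel argument again gives $e_v\ll(\log 2D)/D$. ∎

### 1.3. The height pairing

Let $J=\mathrm{Pic}^0_{X/F}$. Over $\bar F$ it is the product of the Jacobians of the components. We send a point $x$ to the class of $x-\xi$ in $J(\bar F)\otimes\mathbb Q$, using the class $\xi$ of its component. This map commutes with the Galois action, with $\mathrm T(\mathfrak a)$ and with $w$. Write $\langle x,y\rangle$ for the Néron–Tate pairing of the images. It vanishes for points on different components.

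On the square of a component, let $\bar\Delta$ be the diagonal with the Green's functions $g_v$. By the Hodge index theorem [8],
$$\mathcal P=p_1^*\xi+p_2^*\xi-\bar\Delta-\xi^2$$
is the pull-back of the Poincaré bundle with its canonical metric; see [34]. Its height is $\langle x,y\rangle$. Thus for distinct points on one component,
$$\langle x,y\rangle=h_\xi(x)+h_\xi(y)-\xi^2-\sum_v g_v(x,y).\tag{1.3.1}$$
Let $\mathcal N$ be the restriction of $\mathcal P$ to the diagonal.

**Proposition 1.3.1.**

1. *If $x\ne y$, then $\langle x,y\rangle\le C\,(h(x)+h(y)+\mathcal E)/N$.*
2. *For every $x$, $\langle x,x\rangle=2g\,h_\xi(x)+O(\mathcal E)$. Moreover $\mathcal N\cdot\xi\ll\mathcal E$.*
3. *If $y$ lies in $\mathrm T(\mathfrak a)x$ or in $w\mathrm T(\mathfrak a)x$, then $h(y)\le h(x)+O(\log^2(2N|\mathfrak a|))$. This follows from corresponding inequalities between the metrics at each place.*

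*Proof.* Part 1 is immediate from (1.3.1).

At a finite place $v$, a point of $Y$ lies in a maximal open disc. Let $u$ be a coordinate, centred at the point, which identifies that disc with the unit disc. The differential $du$ has norm one for $\bar\omega$. At an archimedean place the same holds, up to a constant, for the universal covering disc.

We use the theorem of Dwork and Robba [7]: in residue characteristic $\ell$, a finite étale covering of degree $m$ of the open unit disc splits over every open disc of radius $|\ell|^{1/(\ell-1)}/m$. Consider a covering of $Y$ by a Shimura curve, of degree $m$, whose level is maximal outside $\mathfrak c\mathfrak d$. Away from $\mathfrak c\mathfrak d$ it is étale on the smooth models. So it splits over the discs $|u|<r_v$, for radii satisfying
$$\sum_v\log(1/r_v)\ll\log(2|\mathfrak c|)\,\log(2m).\tag{1.3.2}$$

For part 3, apply this to the curve which defines the correspondence. The disc of radius $r_v$ about $\pi(x)$ lifts to that curve. The other projection maps it into the maximal disc about $\pi(y)$. Schwarz's lemma compares the two metrics within a factor $r_v$, and (1.3.2) gives the assertion.

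For part 2, put
$$\rho_v(x)=\lim_{y\to x}\big(g_v(x,y)+\log|u(y)|\big).$$
By the definition of $\mathcal P$, the metrics of $\mathcal N$ and $2g\xi$ differ by the functions $\rho_v$ and a bounded constant. It suffices to prove that $\sum_v\sup|\rho_v|\ll\mathcal E$.

The sum of $g_v(x,y')$ over $y'\in\pi^{-1}(\pi y)$ is the Green's function of $Y$ at $(\pi x,\pi y)$. Hence $\rho_v\le\rho_v^Y+De_v$. The functions $\rho_v^Y$ are bounded and vanish for almost all $v$.

In the other direction, $g_v(x,\cdot)+\log|u|$ is harmonic on the lifted disc $|u|<r_v$, so $\rho_v\ge-e_v+\log r_v$. At archimedean places we take $r_v=1/2$. The function is then superharmonic up to a bounded error, and the same conclusion holds with an additional $O(1)$. ∎

### 1.4. Points in one Hecke orbit

**Proposition 1.4.1.** *Let $x$ be a non-CM point with $h=h(x)\ge\mathcal E$. Let $y\ne x$ lie in $\mathrm T(\mathfrak a)x$, where $|\mathfrak a|\le M$. Then*
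$$\langle x,y\rangle\ge-M^3N^{o(1)}\big(h/N+\sqrt{h\mathcal E}\big).$$

*Proof.* We may assume that $x$ and $y$ lie on the same component. Let $t$ be the double coset in $\mathrm T(\mathfrak a)$ with $y\in tx$, and let $\sigma$ be its degree. Then $t$ preserves the component and is not the identity, and $x\notin tx$. Let $\Phi$ be the divisor of fixed points of $t$ on the component, and let $f=\deg\Phi$.

*An inequality for $\langle x,tx\rangle$.* Apply $t$ to the second variable of $\mathcal P$ and restrict to the diagonal. This gives the adelic line bundle
$$\mathcal N_t=\sigma\xi+t^*\xi-\sigma\xi^2-\bar t|_\Delta,\tag{1.4.1}$$
whose height is $\langle x,tx\rangle$. Here $\bar t|_\Delta$ is the divisor $\Phi$ with the Green's functions $\sum_{z\in tx}g_v(x,z)$.

The norm of $t$ on $J$ is at most $\sigma$. So both bundles $\sigma\mathcal N\pm\mathcal N_t$ are pull-backs of nef symmetric bundles with their canonical metrics, and they are nef. Put $\mathcal M=\sigma\mathcal N-\mathcal N_t$. Then
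$$0\le\mathcal M\cdot\xi\le2\sigma\,\mathcal N\cdot\xi\ll\sigma\mathcal E.$$

The degree of $\mathcal M$ is $m=(2g-2)\sigma+f$, and $\mathcal M-m\xi+\mathcal P|_{X\times\Phi}$ is trivial on the generic fibre. Since $\mathcal P|_{X\times\Phi}$ is flat and orthogonal to $\xi$, the metric on this trivial bundle is given by the functions
$$c_v-\int g_v(\cdot,z)\,c_1(\mathcal M)_v(z),\qquad\text{where}\quad \sum_v c_v=\mathcal M\cdot\xi-m\xi^2.$$
The measure $c_1(\mathcal M)_v$ is nonnegative and has mass $m$. Evaluating at $x$ therefore gives
$$\sigma\langle x,x\rangle-\langle x,tx\rangle\le m\,h_\xi(x)-\langle x,\Phi\rangle+me+\mathcal M\cdot\xi .$$
By Proposition 1.3.1(2),
$$\langle x,tx\rangle\ge\langle x,\Phi\rangle-O\big((\sigma+f)(\mathcal E+h/N)\big).\tag{1.4.2}$$

*The number of fixed points.* A point of $\Phi$ is given by $[z,b]$ and a nonscalar $\gamma\in B^\times$ fixing $z$, such that a scalar multiple $\gamma_0$ of $b^{-1}\gamma b$ lies in the double coset $t$. Its image on $Y$ is a fixed point of a double coset $t_0$ in $\mathrm T(\mathfrak a)$. This $t_0$ is not the identity, because $Y$ has no elliptic points. By the Lefschetz formula there are at most $M^{1+o(1)}$ such fixed points on $Y$.

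The lifts of one of them correspond to lines in $(\mathcal O_F/\mathfrak n)^2$ which are stable under $\gamma_0$. The field $F(\gamma)$ is totally imaginary. So the discriminant of $\gamma_0$, which generates $(\mathrm{tr}(\gamma)^2/\mathrm{nrd}(\gamma)-4)\mathfrak a$, is nonzero and has norm at most $4^nM$. By Hensel's lemma there are at most $MN^{o(1)}$ stable lines. Thus
$$f\le M^{2+o(1)}N^{o(1)}.$$

*Their heights.* Write (1.4.1) for $t_0$ on $Y$, and intersect it with $\xi$. Let $\sigma_0=\deg t_0$. The Green's functions of $\bar t_0|_\Delta$ are bounded below by $-\sigma_0e_v$. Also $|\mathcal N_{t_0}\cdot\xi|\ll\sigma_0$. By Proposition 1.3.1(3), $t_0^*\xi\cdot\xi\ll\sigma_0\log^2(2M)$.

It follows that the heights of the fixed points of $t_0$ have sum at most $M^{1+o(1)}$. Heights are positive, so each $z\in\Phi$ has $h(z)\le M^{1+o(1)}$. By Proposition 1.3.1(2) and the Cauchy–Schwarz inequality,
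$$|\langle x,\Phi\rangle|\le M^3N^{o(1)}\sqrt{h\mathcal E}.$$

Finally, $\langle x,y\rangle$ is $\langle x,tx\rangle$ minus the pairings of $x$ with the other points of $tx$. Proposition 1.3.1(1) bounds these from above. The result now follows from (1.4.2). ∎

## 2. Two relations in the Jacobian

We apply the theory of Godement and Jacquet to the characteristic function of $\widehat R$. The sign of the resulting functional equation gives the first relation. The vanishing of central values gives the second.

### 2.1. A functional equation

Let $d_F$ be the discriminant of $F$, and put
$$Q=(2\pi)^{-n}d_F\,|\mathfrak d\mathfrak n|^{1/2}\asymp N^{1/2}.$$
Let $K$ be the function with $\int_0^\infty K(t)t^{s-1}dt=\Gamma(s)^n$. It is positive and decreasing. It grows like a power of $\log(1/t)$ at $0$, and is $O(\exp(-t^{1/n}))$ at infinity. In $\mathrm{End}(J)\otimes\mathbb C$, define
$$\Theta(t)=\sum_{\mathfrak a}K(t|\mathfrak a|/Q)\,\mathrm T(\mathfrak a),\qquad \Lambda(s)=Q^s\Gamma(s)^n\sum_{\mathfrak a}\mathrm T(\mathfrak a)|\mathfrak a|^{-s}.$$

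This algebra acts faithfully on $H^1(X(\mathbb C),\mathbb C)$, which is a sum of spaces of $\widehat R^\times$-invariant vectors in automorphic representations $\Pi$ of $B^\times$. By [13], each $\Pi$ corresponds to a Hilbert newform of parallel weight $2$ with trivial central character. Let $L(s,\Pi)$ be its $L$-function, with centre $s=1$.

**Proposition 2.1.1.** *On the part of $J$ belonging to $\Pi$, the operator $\Lambda(s)$ is $\Gamma(s)^nL(s,\Pi)$ times an exponential polynomial. Moreover $\Lambda(2-s)=-w\Lambda(s)$. Consequently $\Theta(1/t)=-t^2w\Theta(t)$, and*
$$(1+w)\,\Theta(1)=0.\tag{2.1.1}$$

*Proof.* Let $\mathfrak p$ be a prime of norm $q$. Let $r=\mathrm{ord}_{\mathfrak p}(\mathfrak d\mathfrak n)$, and let $a$ and $\epsilon_{\mathfrak p}$ be the conductor exponent and the root number of the newform at $\mathfrak p$. The Euler factor of $\sum\mathrm T(\mathfrak a)|\mathfrak a|^{-s}$ is the zeta integral
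$$\int_{R_{\mathfrak p}}|\mathrm{nrd}\,b|^s\,\Pi_{\mathfrak p}(b)\,d^\times b=L_{\mathfrak p}(s,\Pi)\,P_{\mathfrak p}(s).$$
By [10], $P_{\mathfrak p}$ is an operator-valued polynomial in $q^{\pm s}$.

Take an additive character of conductor $\mathcal O_{\mathfrak p}$. The Fourier transform of the characteristic function of $R_{\mathfrak p}$ is $q^{-r}$ times that of $w^{-1}R_{\mathfrak p}$. The main involution preserves $R_{\mathfrak p}$, and $\Pi_{\mathfrak p}(b^{-1})=\Pi_{\mathfrak p}(\bar b)$. So the local functional equation ([10], [13, §§13–14]) reads
$$q^{r(1-s)}\,w_{\mathfrak p}\,P_{\mathfrak p}(2-s)=\eta_{\mathfrak p}\,\epsilon_{\mathfrak p}\,q^{a(1-s)}\,P_{\mathfrak p}(s).$$
Here $\eta_{\mathfrak p}=-1$ if $B$ is ramified at $\mathfrak p$, and $\eta_{\mathfrak p}=1$ otherwise.

The operator $\Lambda(s)$ is the completed $L$-function of the newform multiplied by $\prod_{\mathfrak p}q^{(r-a)s/2}P_{\mathfrak p}(s)$. The root number of the newform is $(-1)^n\prod\epsilon_{\mathfrak p}$. Since $B$ is ramified at $n-1$ real places, $\prod\eta_{\mathfrak p}=(-1)^{n-1}$. Multiplying the functional equations gives $\Lambda(2-s)=-w\Lambda(s)$. The identity for $\Theta$ follows by Mellin inversion. ∎

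### 2.2. Rational divisors

Let $K_1(t)=\int_t^\infty K(u)\,du$. It decreases from $K_1(0)=1$ to $0$. For $L>0$, put
$$\mathrm S(L)=\sum_{\mathfrak a}\frac{K_1(|\mathfrak a|/L)}{|\mathfrak a|}\,\mathrm T(\mathfrak a).$$
By (1.1.1), its degree is at most $L^{1+o(1)}$ for $L\ge1$.

**Proposition 2.2.1.** *For every divisor $Z$ on $X$ rational over $F$ and every $L>0$,*
$$\mathrm S(L)\,Z=w\,\mathrm S(Q^2/L)\,Z\quad\text{in } J(F)\otimes\mathbb R.$$

*Proof.* Split the integral $\Lambda(1)=\int_0^\infty\Theta(t)\,dt$ at $t=Q/L$, and apply Proposition 2.1.1 to the first part. This gives
$$Q^{-1}\Lambda(1)=\mathrm S(L)-w\,\mathrm S(Q^2/L).$$
So we must show that $\Lambda(1)$ kills $J(F)\otimes\mathbb C$. It kills the part belonging to $\Pi$ whenever $L(1,\Pi)=0$.

For the other parts we use the following case of [33, Theorem A]; see also [17] and [25]. Let $A_f/F$ be the abelian variety attached to a Hilbert newform $f$ of parallel weight $2$ with trivial central character. Assume that $n$ is odd, or that some prime divides the level of $f$ exactly once. If $L(1,f)\ne0$, then $A_f(F)$ is finite.

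The hypothesis holds here. Indeed, when $n$ is even, $B$ is ramified at some finite prime, and $R$ is maximal there. By the Eichler–Shimura relation, the factor of $J$ belonging to $\Pi$ and its conjugates is isogenous to a power of $A_f$. So the part of $J(F)\otimes\mathbb C$ belonging to $\Pi$ is zero whenever $L(1,\Pi)\ne0$. ∎

## 3. Consequences of the first relation

We pair (2.1.1) with a point, and use Proposition 1.3.1(1) to discard most of its terms. In 3.1 we keep the multiples of the identity. In 3.2 we keep the terms of prime index.

For a non-CM point $y$, write
$$(1+w)\Theta(1)\,y=\sum_z m(z)\,z,\qquad m(z)\ge0.$$
The number of ideals of norm at most $t$ is $O(t)$, and is $\asymp t$ for $t\ge 1$. Hence $\sum_{\mathfrak k}K(u|\mathfrak k|^2)\ll u^{-1/2}$ for all $u>0$. From (1.1.1) and Lemma 1.1.1 we obtain:

- (a) $\sum_z m(z)\le N^{1+o(1)}$. By Proposition 1.3.1(3), also $\sum_z m(z)h(z)\le N^{1+o(1)}h(y)$.
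- (b) $m(y)\gg Q^{1/2}$, and $m(z)\ll Q^{1/2}$ for every $z$.
- (c) $m(z)\ll(Q/M)^{1/2}$ if $z$ lies in no $\mathrm T(\mathfrak a)y$ or $w\mathrm T(\mathfrak a)y$ with $|\mathfrak a|\le M$.

### 3.1. Pairs of points

**Proposition 3.1.1.** *Let $x\ne y$ be non-CM points with $h=h(x)\ge\mathcal E$ and $h(y)\ll h$. Let $1\le M\le N^{1/2}$, and assume that $x\notin w\mathrm T(\mathfrak a)y$ whenever $|\mathfrak a|\le M$. Then*
$$\langle x,y\rangle\ge-N^{o(1)}\,h\left(M^{-1/2}+M^3\big(N^{-1}+\sqrt{\mathcal E/h}\,\big)\right).$$

*Proof.* If $x\in\mathrm T(\mathfrak a)y$ for some $|\mathfrak a|\le M$, then $y\in \mathrm T(\mathfrak a)x$ and Proposition 1.4.1 applies. Otherwise (c) applies to $z=x$. By (2.1.1), (a) and Proposition 1.3.1(1),
$$0=\sum_z m(z)\langle x,z\rangle\le m(y)\langle x,y\rangle+m(x)\langle x,x\rangle+N^{o(1)}h.$$
Divide by $m(y)$, and use (b), (c) and $Q^{-1/2}\ll M^{-1/2}$. ∎

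### 3.2. A lower bound for the height

The next argument uses Frobenius congruences in the way Dobrowolski [5] used them for algebraic numbers.

**Proposition 3.2.1.** *Let $\mathfrak n$ be square-free, with $N$ sufficiently large. If $x$ is a non-CM point of degree $d\le N^{1/100}$ over $F$, then $h(x)\ge N^{1/5}$.*

*Proof.* Let $Z=x_1+\dots+x_d$ be the sum of the conjugates of $x$. Let $\mathfrak q\nmid\mathfrak d\mathfrak n$ be a prime for which $Z$ and $\mathrm T(\mathfrak q)Z$ are disjoint. By Lemma 1.1.1 and Galois symmetry, the last condition excludes at most $d$ primes.

The reduction of $\mathrm T(\mathfrak q)$ modulo $\mathfrak q$ is the sum of Frobenius and its transpose ([2], [33, Proposition 1.4.10]). The reduction of $Z$ is stable under Frobenius, so it is contained, as a divisor, in the reduction of $\mathrm T(\mathfrak q)Z$. The closures of $Z$ and $\mathrm T(\mathfrak q)Z$ therefore meet above $\mathfrak q$ with multiplicity at least $d$. By Galois symmetry,
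$$\sum_{i}\sum_{v\mid\mathfrak q}g_v(x_i,\mathrm T(\mathfrak q)x)\ge\frac{\log|\mathfrak q|}{n}.$$

Now expand $0=\sum_i\langle x_i,(1+w)\Theta(1)x\rangle$. For the terms $\langle x_i,x_i\rangle$, use (b) and Proposition 1.3.1(2). For the other terms use (1.3.1) and (a), keeping the contributions just found from the primes with $|\mathfrak q|\le Q$. By the prime ideal theorem,
$$Q\ll\sum_{\mathfrak q}\log|\mathfrak q|\ll d\,Q^{1/2}\,(h(x)+\mathcal E).$$
Since $\mathcal E\le N^{o(1)}$, the assertion follows. ∎

## 4. Galois representations

We return to the family $\mathcal A\to S$. In 4.1 we pass to a subgroup of the Galois group which acts through scalars and the derived group. In 4.2 we prove a version of Kempf's theorem modulo prime powers.

Let $H$ be the derived group of $G$. Let $G_1=\mathbb G_m\cdot H$, where $\mathbb G_m$ is the group of scalars, and let $\nu:G\to\mathbb G_m$ be the symplectic multiplier. After shrinking $\mathcal K$, we may assume that $\mathcal K=\prod\mathcal K_p$ and that its image in $G^{\rm ad}(\mathbb A_f)$ lies in the image of $\widehat R_0^\times$. Fix a number field $E$, Galois over $\mathbb Q$, which contains $F$ and the reflex field.

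### 4.1. The cyclotomic character

Let $k\supset E$ and $s\in S(k)$. Choose a point $\tilde s$ above $s$ at infinite level. The formula $\gamma\tilde s=\tilde s\rho(\gamma)$ defines a representation
$$\rho:\mathrm{Gal}(\bar k/k)\to\mathcal K.$$
It is the representation on the Tate module of $\mathcal A_s$, and $\nu\circ\rho$ is the cyclotomic character $\chi$.

Let $\mathcal G$ be the group of elements of $\mathrm{Gal}(\bar{\mathbb Q}/E)$ whose restriction to $E^{\rm ab}$ is the Artin symbol of an idele in $\widehat{\mathbb Z}^\times$. It is normal in $\mathrm{Gal}(\bar{\mathbb Q}/\mathbb Q)$.

**Lemma 4.1.1.**

1. *The representation $\rho$ maps $\mathcal G\cap\mathrm{Gal}(\bar k/k)$ into $G_1(\mathbb A_f)$.*
2. *If $\chi^m\equiv1\pmod M$ on a subgroup of index at most $d$ in $\mathcal G$, where $m\ge 1$, then $M\ll_m d^2$.*

*Proof.* The torus $T=G/G_1$ has compact real points. The map from the Galois group to $T(\mathbb Q)\backslash T(\mathbb A_f)$ induced by $\rho$ is the reciprocity law for the Shimura variety of $T$. It comes from a homomorphism $\mathrm{Res}_{E/\mathbb Q}\mathbb G_m\to T$, which is trivial on $\mathbb G_m$ because $T$ is anisotropic. The image of the neat group $\mathcal K$ meets $T(\mathbb Q)$ trivially. This proves part 1.

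On the Artin symbol of $u\in\widehat{\mathbb Z}^\times$, the character $\chi$ takes the value $u^{\pm[E:\mathbb Q]}$. So in part 2 we have $\varphi(M)\le d\,(2m[E:\mathbb Q])^{j}$, where $j$ is the number of prime factors of $M$. This implies $M\ll_m d^2$. ∎

### 4.2. Unstable vectors

Choose integral $H$-invariant homogeneous polynomials $f_1,\dots,f_l$ on $V_{\mathbb Z}$, all of the same even degree $2b$, whose common zeros are the unstable vectors. For $\gamma\in G_1$ we have
$$f_i(\gamma v)=\nu(\gamma)^b f_i(v).\tag{4.2.1}$$

If $B$ is split at $\mathfrak p\mid p$, then $\mathcal K_p$ maps to $\mathrm{PGL}_2(\mathcal O_{\mathfrak p})$. When $\gamma$ fixes a line $\ell_{\mathfrak p}$ modulo $p^j$, let $\alpha_{\mathfrak p}(\gamma)\in(\mathcal O_{\mathfrak p}/p^j)^\times$ be its eigenvalue on the line divided by its eigenvalue on the quotient.

**Proposition 4.2.1.** *There are constants $c_0>0$, $C_0$ and an integer $m\ge1$ with the following property. Let $p^r\ge C_0$. Let $v\in V_{\mathbb Z}\otimes\mathbb Z_p$ be not divisible by $p$, with $f_i(v)\equiv0\pmod{p^r}$ for all $i$. Then there exist*

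- *an integer $j$ with $c_0r\le j\le r$,*
- *a nonempty set $I$ of primes $\mathfrak p\mid p$ at which $B$ is split,*
- *lines $\ell_{\mathfrak p}\in\mathbb P^1(\mathcal O_{\mathfrak p})$ and integers $n_{\mathfrak p}$, for $\mathfrak p\in I$,*

*such that every $\gamma\in\mathcal K_p\cap G_1(\mathbb Q_p)$ with $\gamma v\equiv v\pmod{p^r}$ fixes each $\ell_{\mathfrak p}$ modulo $p^j$ and satisfies*
$$\nu(\gamma)^m\equiv\prod_{\mathfrak p\in I}\mathrm N_{F_{\mathfrak p}/\mathbb Q_p}\big(\alpha_{\mathfrak p}(\gamma)\big)^{n_{\mathfrak p}}\pmod{p^j}.\tag{4.2.2}$$

*Proof. The statement over a field.* Let $\Omega$ be a field of characteristic zero, and let $v\in V_\Omega$ be nonzero and unstable. By Kempf [16], $v$ has an optimal destabilizing cocharacter $\lambda$ defined over $\Omega$. The associated parabolic subgroup $P\ne H$ contains the stabilizer of the line through $v$.

Let $v_0$ be the component of $v$ of lowest $\lambda$-weight. By the theorem of Kirwan and Ness [26, §9], there is a homogeneous polynomial on that weight space, of degree $a>0$, which is nonzero at $v_0$ and is semi-invariant under the Levi subgroup. Its character $\psi$ is a multiple of the character dual to $\lambda$, so $\psi$ is defined over $\Omega$.

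Let $\gamma\in G_1(\Omega)$ fix $v$. Over $\bar\Omega$ write $\gamma=u\gamma_1$, with $u$ a scalar and $\gamma_1\in H$. Then $\gamma_1\in P$ and $u^a\psi(\gamma_1)=1$. Also $\nu(\gamma)=u^2$.

Write $F\otimes\Omega$ as a product of fields. The group $P$ is the stabilizer of lines at a nonempty set of factors where $B$ splits. A power of $\psi$ is a product of powers of the norms of the corresponding characters $\alpha$. So (4.2.2) holds as an equality on the stabilizer of $v$, for some exponent $m_0\geq1$.

*Passage to prime powers.* Suppose that the proposition is false. For each $i\geq1$, choose a counterexample $(p_i,r_i,v_i)$ to the constants $(c_0,C_0,m)=(1/i,\,i,\,i!)$. Fix a nonprincipal ultrafilter, and take all limits along it. Let $\mathcal O$ be the ultraproduct of the rings $\mathbb Z_{p_i}$, and put
$$\mathfrak m=\{(a_i):\ \lim\,\mathrm{ord}_{p_i}(a_i)/r_i>0\}.$$
Then $\mathcal O/\mathfrak m$ is a valuation ring. Its fraction field $\Omega$ has characteristic zero, since $p_i^{r_i}\to\infty$. The vectors $v_i$ define a nonzero unstable vector $v\in V_\Omega$.

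The ring $\mathcal O_F\otimes\mathcal O$ is a finite product of ultraproducts $\mathcal O'$ of completions $\mathcal O_{\mathfrak p_i}$. Either $r_i\to\infty$, or $p_i\to\infty$ and the $p_i$ are unramified in $F$. In both cases $\mathfrak m\mathcal O'$ is given by the same limit condition as $\mathfrak m$. So the rings $\mathcal O'/\mathfrak m\mathcal O'$ are valuation rings, and their fraction fields are the factors of $F\otimes\Omega$.

If $B$ is ramified at the $\mathfrak p_i$, then it remains a division algebra over the corresponding factor. Indeed, in that case $r_i\to\infty$, while the reduced norm of a primitive element of the maximal order has bounded valuation.

Apply the statement over $\Omega$. The lines it gives are spanned by primitive vectors, so they lift to sequences of lines $\ell_{\mathfrak p_i}$. Let $j_i\in[0,r_i]$ be the largest integer for which the conclusion holds with these lines and with the exponents $m_0$, $n_{\mathfrak p}$.

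If $\lim j_i/r_i=0$, choose $\gamma_i$ for which the conclusion fails modulo $p_i^{j_i+1}$. The $\gamma_i$ define an element of $G_1(\Omega)$ which fixes $v$ and violates the statement over $\Omega$. Therefore $\lim j_i/r_i>0$. For a suitable large $i$ we then have $j_i\ge r_i/i$ and $m_0\mid i!$. This contradicts the choice of $(p_i,r_i,v_i)$. ∎

## 5. Proof of the main theorems

We first prove Theorem B from Sections 1–3, and then deduce Theorem A with the help of Section 4.

### 5.1. Proof of Theorem B

Take $c=\min(\varepsilon/12,\,1/600)$, and put $L=N^{2c}$ and $M=N^{8c}$. Let $Z=x_1+\dots+x_d$ be the sum of the conjugates of $x$, so that $d\le N^c$. Put $h=h(x)$. By Lemma 1.2.1 and Proposition 3.2.1, either hypothesis of the theorem gives $h\ge N^{1/10}\mathcal E$ for large $N$. In particular $\langle x,x\rangle\asymp h$.

Suppose that the conclusion fails. By Galois symmetry,
$$x\notin w\mathrm T(\mathfrak a)x_i\qquad\text{for all } i \text{ and all } |\mathfrak a|\le N^{12c}=ML^2.\tag{5.1.1}$$
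We estimate both sides of the identity
$$\langle x,\mathrm S(L)Z\rangle=\langle x,w\,\mathrm S(Q^2/L)Z\rangle,$$
which holds by Proposition 2.2.1.

*The right side.* The divisor $w\,\mathrm S(Q^2/L)Z$ is effective, of degree at most $dN^{1+o(1)}/L$. By (5.1.1) and Lemma 1.1.1, it contains $x$ with multiplicity $O(dN^{-12c})$. By Proposition 1.3.1, the right side is at most
$$N^{o(1)}\,dh/L+O(dhN^{-12c})\le N^{-c+o(1)}h.$$

*The left side.* The terms $\mathrm T(\mathfrak b)$ of $\mathrm S(L)$ with $|\mathfrak b|>L^2$ contribute $O(h/N)$, by the Cauchy–Schwarz inequality and the decay of $K_1$. In the remaining terms the point $x$ has multiplicity at least $K_1(1/L)\ge1/2$.

Let $y\ne x$ lie in $\mathrm T(\mathfrak b)x_i$ with $|\mathfrak b|\le L^2$. Then $h(y)\ll h$. If $x$ were in $w\mathrm T(\mathfrak a)y$ with $|\mathfrak a|\le M$, it would be in $w\mathrm T(\mathfrak a\mathfrak b)x_i$, contrary to (5.1.1). So Proposition 3.1.1 applies. Since $M^3N^{-1/20}\le N^{-4c}$, it gives
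$$\langle x,y\rangle\ge-N^{-4c+o(1)}h.$$
These points have total multiplicity at most $dL^{1+o(1)}\le N^{3c+o(1)}$. So the left side is at least
$$\tfrac12\langle x,x\rangle-N^{-c+o(1)}h.$$

The two estimates are incompatible for large $N$. ∎

### 5.2. Proof of Theorem A

*Reductions.* After an extension of $k$ of bounded degree, we may assume that $k\supset E$ and that $A=\mathcal A_s$ with $s\in S(k)$. For the same reason we may shrink $\mathcal K$. Put $d=[k:\mathbb Q]$.

For abelian varieties of CM type and given dimension, the torsion is bounded polynomially in $d$ by [30]. So we assume that $A$ is not of CM type.

Fix two choices of $R_0$ whose levels have coprime norms. For one of them, $A(k)$ has a point of order $M$, where $M$ is prime to $|\mathfrak n_0|$ and
$$M\ge\big(\#A(k)_{\rm tors}\big)^{1/(4\dim A)}.$$
It suffices to find $\eta>0$ such that the inequality $d\le M^\eta$ is impossible for large $M$. So assume that $d\le M^\eta$, with $\eta$ small and $M$ large.

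By [29, Proposition 2.9], $\#A(k)_{\rm tors}$ is bounded by a polynomial in $d$ and the Faltings height of $A$, the polynomial depending only on $\dim A$. The Faltings height is $O(h)$, where $h$ is the height of the image of $s$ on $Y$. Hence $h\ge M^{c_1}$, for a constant $c_1>0$ which does not depend on the small number $\eta$.

Put $\delta=c_1/(10n)$, and choose a divisor $M_1$ of $M$ as follows.

- *Case 1.* If $M$ has a prime factor $p\ge M^{\delta/2}$, take $M_1=p$.
- *Case 2.* Otherwise take any divisor with $M^{\delta/2}\le M_1\le M^\delta$.

By decreasing $\eta$, we can make $d$ smaller than any prescribed positive power of $M_1$.

*Construction of the level.* Let $v\in V_{\mathbb Z}\otimes\widehat{\mathbb Z}$ lift a rational point of order $M_1$. Put $\Gamma=\mathcal G\cap\mathrm{Gal}(\bar k/k)$, a subgroup of index at most $d$ in $\mathcal G$. Let $M_2$ be the greatest common divisor of $M_1$ and the $f_i(v)$. By Lemma 4.1.1(1) and (4.2.1), we have $\chi^b\equiv1\pmod{M_1/M_2}$ on $\Gamma$. So $M_2\gg M_1/d^2$ by Lemma 4.1.1(2).

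Apply Proposition 4.2.1 to each $p^r\|M_2$ with $p^r\ge C_0$. Let $M_3$ be the product of the resulting powers $p^j$. Let $\mathfrak n$ be the product, over these $p$ and over $\mathfrak p\in I$, of the $\mathfrak p$-parts of $p^j\mathcal O_F$. Then $\mathfrak n$ is prime to $\mathfrak d$, and
$$M_3\gg(M_1/d^2)^{c_0},\qquad M_3\le N\le M_3^{\,n}.\tag{5.2.1}$$
In Case 1 the ideal $\mathfrak n$ is square-free, since $p$ is large. In Case 2 we have $N\le M^{n\delta}$, so $h\ge N^{10}$.

The group $\mathrm{Gal}(\bar k/k)$ may be larger than $\Gamma$, so we check that it too fixes the lines. In the proof of Proposition 4.2.1, the parabolic $P$ is normalized by the whole stabilizer of $v$ in $G$. This is because Kempf's construction for $H$, made with the Killing form, is equivariant under $G$. We may therefore define $j_i$ in that proof with the further requirement that every $\gamma\in\mathcal K_{p_i}$ fixing $v_i$ modulo $p_i^{r_i}$ fix the lines modulo $p_i^{j_i}$. The argument is unchanged, and we use the proposition in this form.

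Let $\tilde x$ be the image of $\tilde s$ in the tower of curves attached to $G^{\rm ad}$. Translate $\tilde x$ by an element of $\widehat R_0^\times$ so that the $\ell_{\mathfrak p}$ become the standard lines. Then $\tilde x$ defines a non-CM point $x\in X(k)$ with $h(x)=h$. The formula $\gamma\tilde x=\tilde x\bar\rho(\gamma)$ defines a representation $\bar\rho$ with values in the image of $\widehat R^\times$.

*Reversal.* Apply Theorem B with $\varepsilon=1/(2n)$. Its degree hypothesis holds by (5.2.1) if $\eta$ is small. We obtain $\sigma\in\mathrm{Gal}(\bar F/F)$ and $\beta\in w\widehat R$ such that
$$\sigma\tilde x=\tilde x\beta .$$
Here the reduced norm of $\beta$ generates $\mathfrak a\mathfrak d\mathfrak n$, and $|\mathfrak a|\le M_3^{1/2}$.

Let $\gamma\in\Gamma\cap\sigma^{-1}\Gamma\sigma$, and put $\gamma'=\sigma\gamma\sigma^{-1}$. The group $G^{\rm ad}(\mathbb A_f)$ acts freely on the orbit of the non-CM point $\tilde x$. So the equality $\gamma'\sigma\tilde x=\sigma\gamma\tilde x$ gives
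$$\bar\rho(\gamma')\,\beta=\beta\,\bar\rho(\gamma).$$

Fix $\mathfrak p\mid\mathfrak n$. Let $\theta$ generate $\mathfrak n\mathcal O_{\mathfrak p}$, and assume that $t=\mathrm{ord}_{\mathfrak p}\mathfrak a$ is less than $\mathrm{ord}_{\mathfrak p}\theta$. Represent $\bar\rho(\gamma)$ and $\bar\rho(\gamma')$ by matrices $u,u'\in R_{\mathfrak p}^\times$ with $u'\beta=\beta u$. We can write
$$\beta_{\mathfrak p}=\begin{pmatrix}\theta a_{11}&a_{12}\\ \theta a_{21}&\theta a_{22}\end{pmatrix},\qquad a_{ij}\in\mathcal O_{\mathfrak p},\qquad\mathrm{ord}_{\mathfrak p}(a_{12}a_{21})=t.$$
The two off-diagonal entries of $u'\beta=\beta u$ give
$$a_{12}(u'_{11}-u_{22})\equiv a_{21}(u'_{22}-u_{11})\equiv0\pmod\theta.$$
Therefore $\alpha_{\mathfrak p}(\gamma)\,\alpha_{\mathfrak p}(\gamma')\equiv1$ modulo $\theta\mathfrak p^{-t}$.

Multiply the congruences (4.2.2) for $\gamma$ and $\gamma'$. Since $\chi(\gamma')=\chi(\gamma)$, we get
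$$\chi(\gamma)^{2m}\equiv1\pmod{M_3/\gcd(M_3,|\mathfrak a|)}.$$
This holds on a subgroup of index at most $d^2$ in $\mathcal G$. By Lemma 4.1.1(2), $M_3^{1/2}\ll d^4$. For small $\eta$ and large $M$ this contradicts (5.2.1). ∎
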